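\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[a4paper,total={6in,8.6in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\q}{\mathsf{q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sig}{\mathrm{Sig}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\wt}{\widetilde}
\newcommand{\ovl}{\overline}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \emph{#1}\ }

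\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\title[$C^0$-discontinuity of the spectral norm]{On $C^0$-discontinuity of the spectral norm for monotone symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kawamoto proved that the spectral norm is $C^0$-continuous on negative monotone symplectic manifolds. On monotone ones he proved that, near the identity, it stays close to a bounded integer multiple of the rationality constant $\lambda_0$. We show that this multiple cannot be removed. In every even dimension at least $32$ we construct a closed monotone symplectic manifold and Hamiltonian diffeomorphisms $\phi_s$ which converge uniformly to the identity and satisfy $\liminf\gamma(\phi_s)\geq\lambda_0$. The displacement energy of their supports tends to zero. The proof combines Seidel elements with a congruence modulo $7$ that comes from exotic spheres.
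\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The spectral norm $\gamma$ is defined by Floer theory, while the $C^0$-metric only records how far points move. Nevertheless $\gamma$ is often $C^0$-continuous, and much of what is known about Hamiltonian homeomorphisms rests on this. Continuity is due to Viterbo \cite{Vit92} for $\R^{2n}$, to Seyfaddini \cite{Sey13} for closed surfaces, to Buhovsky--Humili\`ere--Seyfaddini \cite{BHS21} for symplectically aspherical manifolds, to Shelukhin \cite{Sh22} and Kawamoto \cite{Kaw22} for $\C P^n$, and to Kawamoto \cite{Kaw22} for negative monotone manifolds. The question for a general closed manifold is recorded in \cite{BHS21}. For monotone manifolds, \cite{Kaw22} controls $\gamma$ near the identity up to a bounded multiple of the rationality constant and leaves continuity open. In this paper we show that continuity fails in the monotone class.

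\subsection{Set-up}
We follow the conventions of \cite{Kaw22}. A closed connected symplectic manifold $(M,\omega)$ is
\begin{itemize}
\item rational if $\omega(\pi_2(M))=\lambda_0\Z$ with $\lambda_0>0$;
\item monotone (resp.\ negative monotone) if $\omega=\lambda c_1$ on $\pi_2(M)$ with $\lambda>0$ (resp.\ $\lambda<0$).
\end{itemize}
The minimal Chern number $N_M$ is the positive generator of $c_1(\pi_2(M))$. We write $e(\cdot)$ for the displacement energy and $B(r)$ for the open ball of radius $r$ in standard $\R^{24}$.

\subsection{$C^0$-topology}
Fix a Riemannian distance $d$ on $M$ and put $d_{C^0}(\phi,\psi)=\max_x d(\phi(x),\psi(x))$. A Hamiltonian homeomorphism is a homeomorphism which is a uniform limit of elements of $\Ham(M,\omega)$.

\subsection{Spectral norms}
Fix a field $\K$ of characteristic zero. If $\wt\phi\in\wt\Ham(M,\omega)$ is generated by $H$, then
\[\gamma(\wt\phi)=\gamma(H)=c(H,[M])+c(\ovl H,[M]),\]
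where $c$ is the spectral invariant of Schwarz \cite{Sch00} and Oh \cite{Oh05} over $\K$, and $\ovl H$ generates the inverse path. The spectral norm of $\phi\in\Ham(M,\omega)$ is
\[\gamma(\phi)=\inf_{\ell\in\pi_1\Ham(M,\omega)}\gamma(\wt\phi\,\ell),\]
where $\wt\phi$ is any lift of $\phi$.

\subsection{Main results}
Our starting point is the following theorem.

\begin{theo}[{\cite[Theorems 1, 4 and 6]{Kaw22}}]\label{kaw}
Let $(M,\omega)$ be rational. For every $\varepsilon>0$ there is $\delta>0$ such that every Hamiltonian $H$ with $d_{C^0}(\id,\phi_H)<\delta$ satisfies
\[|\gamma(H)-l\lambda_0|<\varepsilon\]
for some integer $l$. If $M$ is monotone one can take $l\leq\dim(M)/N_M$. If $M$ is negative monotone one can take $l=0$.
\end{theo}

Some Hamiltonians do have $l\neq0$, for example the full rotation of $S^2$. Continuity of $\gamma$ at the identity asks only that each $C^0$-small $\phi$ have \emph{one} generating Hamiltonian with $l=0$. We prove that this can fail.

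\begin{theo}\label{main}
Let $n\geq16$. There exist a closed monotone symplectic manifold $(M^{2n},\omega)$ with $N_M=7$, a closed symplectic manifold $V$, a codimension zero symplectic embedding $V\times B(1)\subset M$, and a smooth family $\phi_s\in\Ham(M,\omega)$, $0<s\leq1$, with the following properties.
\begin{enumerate}
\item $\phi_s$ is supported in $V\times B(s)$, and $d_{C^0}(\id,\phi_s)\to0$ as $s\to0$.
\item Over every field of characteristic zero,
\[\liminf_{s\to0}\gamma(\phi_s)\geq\lambda_0.\]
\end{enumerate}
In particular $\gamma:(\Ham(M,\omega),d_{C^0})\to\R$ is not continuous.
\end{theo}

\begin{remark}
\begin{enumerate}
\item Thus the continuity theorem for negative monotone manifolds has no positive counterpart, and the hypothesis $N_M>\dim(M)$ in \cite[Theorem 4(2)]{Kaw22} cannot simply be dropped.
\item We do not claim that $32$ is the least possible dimension, and our method gives nothing below it. It also needs an infinite fundamental group, so the simply connected monotone case is not settled here.
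\end{enumerate}
\end{remark}

\subsection{Application 1: The support of a Hamiltonian diffeomorphism}
The energy-capacity inequality bounds $\gamma(H)$ by twice the displacement energy of the support of $H$. There is no such bound in terms of the support of the time-one map.

\begin{corol}\label{support}
On the manifolds of Theorem \ref{main} we have $e(\Supp\,\phi_s)\to0$, while the spectral norm and the Hofer norm of $\phi_s$ stay bounded away from zero.
\end{corol}

\subsection{Application 2: Hamiltonian homeomorphisms}
The spectral and the uniform limit of a family can disagree, even when both exist and the uniform limit is the identity.

\begin{corol}\label{homeo}
Let $M$ and $\phi_s$ be the manifold and the family constructed for Theorem \ref{main}.
\begin{enumerate}
\item As $s\to0$, the family $\phi_s$ converges in the $\gamma$-completion of $\Ham(M,\omega)$ to a non-trivial element of finite order.
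\item There is $\delta>0$ such that, for all small $s$, every Hamiltonian isotopy from $\id$ to $\phi_s$ leaves the $\delta$-neighbourhood of $\id$ for $d_{C^0}$.
\end{enumerate}
\end{corol}

\subsection{Strategy and origin of the ideas}
We start from a product $\Sigma^{12}\times\C P^6\times V$ with $\pi_2(\Sigma)=\pi_2(V)=0$. We reglue it along a subcritical isotropic sphere in each fibre over $V$, using a family of diffeomorphisms of the $6$-disc derived from an exotic $7$-sphere. A certain Hamiltonian loop of the product survives the regluing only as a path, and the endpoint of this path can be made $C^0$-small. An integer $\nu$ attached to the path is prime to $7$. On the reglued manifold, $\nu$ is divisible by $7$ for every genuine loop, and it vanishes when the spectral norm is small. Hence no loop can cancel the spectral norm of the path.

Several ingredients are borrowed. Commutators of a Dehn twist with cotangent lifts of exotic diffeomorphisms, and their use for regluing, are due to Dimitroglou Rizell--Evans \cite{DRE15}. Our small endpoint is a form of the Milnor--Munkres pairing, which Casals--Keating--Smith \cite{CKS18} realised symplectically on a non-standard disc. Producing families in $\Diff(D^6,\partial)$ from $\Theta_7$ by periodicity is the method of Crowley--Schick--Steimle \cite{CSS18}, there at the prime $2$. Section \ref{sec-seidel} adapts McDuff's ring splitting arguments \cite{McD00}. Section \ref{sec-congruence} uses Sullivan's $K$-theory orientation, for which see \cite{MM79}.

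\section{Preliminaries}

\subsection{Quantum cohomology and Seidel elements}
Let $M$ be monotone. Its quantum cohomology consists of Laurent series $c=\sum c_d\q^d$ with $c_d\in H^*(M;\K)$, where $\q$ has degree $2N_M$ and records the area $\lambda_0$. Put $v(c)=-\lambda_0\min\{d:c_d\neq0\}$.

A loop $\ell\in\pi_1\Ham(M,\omega)$ defines a Hamiltonian fibration $E_\ell\to S^2$. Let $i:M\to E_\ell$ be a fibre, let $i_!$ be the Gysin map, and let $x=i_!1\in H^2(E_\ell)$. By the Wang sequence, $\ker i^*=\operatorname{im}i_!$. The genus zero Gromov--Witten invariants of $E_\ell$ satisfy the divisor axiom, define an associative product, and vanish in classes of negative degree over $S^2$. We use the following facts from \cite{Sei97}, \cite{LMP99} and \cite[Theorem 1.1, Proposition 1.6, Sections 2.1 and 3.1]{McD00}.
\begin{itemize}
\item[(S1)] $E_\ell$ has a section, so $i$ is an isomorphism on $\pi_1$. The map $i^*$ is onto in rational cohomology.
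\item[(S2)] For a spherical class $C$ in the fibre,
\[\langle b,b',i_!c\rangle^{E_\ell}_{C}=\langle i^*b,i^*b',c\rangle^M_C.\]
\item[(S3)] For each section class $\sigma$ there is a homogeneous invertible Seidel element $\cS=\cS_{\ell,\sigma}$ such that
\[\int_M(\cS*c)\cup c'=\sum_C\langle i_!c,i_!c'\rangle^{E_\ell}_{\sigma+C}\ \q^{\omega(C)/\lambda_0}.\]
\end{itemize}

\subsection{Hamiltonian spectral invariants}
On $\wt\Ham(M,\omega)$ the function $\gamma$ is non-negative, subadditive, and invariant under inversion and conjugation. It is bounded by the Hofer length. We also use
\begin{equation}\label{energy}
\gamma(H)\leq2e(\Supp\,H),\qquad \gamma(\ell)=v(\cS_{\ell,\sigma})+v(\cS_{\ell,\sigma}^{-1});
\end{equation}
see \cite{Ush10}, \cite[Chapter 12]{MS04}, or the list of properties in \cite[Section 2]{Kaw22}.

\begin{lemma}\label{scalar}
If $\gamma(\ell)<\lambda_0$, then $\cS_{\ell,\sigma}$ is a non-zero constant for some $\sigma$.
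\end{lemma}

\begin{proof}
By \eqref{energy}, $\gamma(\ell)=0$. Changing $\sigma$ multiplies $\cS$ by a power of $\q$, so we may assume $v(\cS)=v(\cS^{-1})=0$. The $\q^0$-terms of $\cS$ and $\cS^{-1}$ are homogeneous and have cup product $1$, so they have degree zero. Hence $\cS$ has degree zero, and the coefficient of $\q^d$ has negative degree for $d>0$.
\end{proof}

\subsection{Fibred Hamiltonian isotopies}\label{sec-fibred}
Let $\pi:M\to V$ be a fibre bundle with closed connected fibre over a closed symplectic manifold $(V,\omega_V)$. Let $\Omega$ be a closed two-form on $M$ which is non-degenerate on the fibres. By Thurston's argument, $\omega_\kappa=\Omega+\kappa\pi^*\omega_V$ is symplectic for large $\kappa$. Fix an open set $O\subset M$ which meets every fibre and for which $H^1(M;\R)\to H^1(O;\R)$ is injective.

A function $H_t$ vanishing on $O$ generates, fibre by fibre, a vertical vector field $X_t$ and an isotopy $\Phi_t$. We call $\Phi_t$ a \emph{fibred Hamiltonian isotopy}. We have
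\[\Phi_t^*\Omega=\Omega+d\Xi_t,\qquad \Xi_t=\int_0^t\Phi_{t'}^*(\iota_{X_{t'}}\Omega+dH_{t'})\,dt'.\]
The form $\Xi_t$ vanishes on $O$ and on vertical vectors. A closed one-form vanishing on vertical vectors comes from $V$, so these properties determine $\Xi_t$ from the single map $\Phi_t$.

For large $\kappa$ the forms $\omega_\kappa+\tau\,d\Xi_t$, $0\leq\tau\leq1$, are symplectic. Moser's method with the primitive $\Xi_t$ gives diffeomorphisms $m_{t,\tau}$ pulling them back to $\omega_\kappa$. Put
\[\Phi_t^\kappa=\Phi_t\circ m_{t,1}.\]
This is a symplectic isotopy fixing $O$ pointwise, hence a Hamiltonian isotopy of $(M,\omega_\kappa)$. Varying $\tau$ deforms it to $\Phi_t$ through diffeomorphisms.

Suppose now that $M\setminus O$ contains a trivial subbundle $V\times B(1)$ on which $\Omega$ is the standard form of $B(1)$. We regard a smooth map $\Psi:V\to\Symp_c(B(1))$ as a diffeomorphism of $M$, and we write $\Psi_s$ for its Alexander rescaling $\zeta\mapsto s\Psi(\zeta/s)$.

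\begin{lemma}\label{rescale}
For all large $\kappa$, the maps $\Psi_s^\kappa$ are defined for every $0<s\leq1$, are supported in $V\times B(s)$, and converge uniformly to $\id$ as $s\to0$. The same holds for a compact family of maps $\Psi$. The Moser corrections commute with translations of the support, and with products of maps supported in disjoint balls.
\end{lemma}

\begin{proof}
Let $\lambda_{\rm st}$ be a primitive of the standard form. Then $\Xi=\Psi^*\lambda_{\rm st}-\lambda_{\rm st}-dG$, where $G$ is the compactly supported fibrewise primitive of $\Psi^*\lambda_{\rm st}-\lambda_{\rm st}$. If $\Psi$ is supported in a ball, then $\Xi$ and the Moser field are supported in the product of $V$ with that ball. This gives the statements on supports, translations and products.

Multiplication by $s$ in $B(1)$ conjugates the construction for $(\Psi,\kappa/s^2)$ to the construction for $(\Psi_s,\kappa)$. So one $\kappa$ serves for all $s$. Since $\Xi$ vanishes on vertical vectors, the Moser field is the horizontal lift of its projection to $V$. For $(\Psi,\kappa/s^2)$ this projection is $O(s^2/\kappa)$. Thus $\Psi_s^\kappa$ moves points by $O(s)$.
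\end{proof}

\subsection{Diffeomorphisms of the six-disc}
Let $P^m=S^{m-1}\cup_7e^m$. A based map $P^m\to\Diff_c(\R^6)$ has a derivative $P^{m+6}=S^6\wedge P^m\to GL(6,\R)$. Its complexification defines a class in $\wt K^{-1}(P^{m+6})$.

\begin{lemma}\label{disc}
There is a based map $P^{13}\to\Diff_c(\R^6)$ whose derivative is non-zero in $\wt K^{-1}(P^{19})=\Z/7$.
\end{lemma}

\begin{proof}
We use Morlet's equivalence $\Diff_c(\R^6)\simeq\Omega^7(PL_6/O_6)$. Under it the derivative corresponds, up to sign, to the map $PL_6/O_6\to BO_6$; see \cite[Section 4]{BL74} and \cite{CSS23}. Moreover $\pi_7(PL_6/O_6)\cong\pi_7(PL/O)=\Theta_7=\Z/28$; see \cite{KM63} and \cite[Section 1.3]{CSS18}. Extend an element of order $7$ to a map $\varphi:P^8\to PL_6/O_6$.

Localise at $7$. The stable stems $\pi_7^s$ and $\pi_8^s$ vanish, so $\pi_8BPL\cong\pi_8(G/PL)=\Z_{(7)}$. Since $\Theta_8=\Z/2$ and $\pi_7BO=0$, there is an exact sequence
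\[0\to\pi_8BO\to\pi_8BPL\to\Z/7\to0.\]
Hence $[P^8,BO]\to[P^8,BPL]$ is zero, and $[P^8,PL/O]\to[P^8,BO]$ is onto. Both groups in the last map are $\Z/7$, and $\varphi$ is non-zero in the first. As $\pi_8BO\cong\pi_8BU$, the map $\varphi$ gives a non-zero class in $\wt K^0(P^8)$.

The Adams map $P^{20}\to P^8$ exists and is an isomorphism in $K$-theory \cite{Ad66}, \cite{CN86}. Compose $\varphi$ with it and take the adjoint.
\end{proof}

\subsection{The signature class}\label{sec-signature}
Let $Y$ be a closed nilmanifold. For a closed oriented even-dimensional manifold $E$ with a map $\varpi:E\to Y$, let $\Sig(E)\in K_0(Y)$ be the push-forward of the class of the signature operator. It is an invariant of oriented bordism over $Y$, and $\Sig(E\times Q)=\operatorname{sign}(Q)\Sig(E)$ for a closed oriented $4$-manifold $Q$ \cite{Ros99}, \cite{RW06}.

It is also invariant under oriented homotopy equivalences over $Y$. Indeed, its image in $K_0(C^*_r\pi_1Y)$ is homotopy invariant \cite{Kas88}, \cite{HS92}, and the assembly map is an isomorphism for torsion-free amenable groups \cite{HK01}.

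\begin{lemma}\label{sig}
If $E$ is a smooth fibre bundle over $S^2$, then $16\,\Sig(E)=0$.
\end{lemma}

\begin{proof}
A K3 surface $Q$ is almost parallelisable, so there is a degree one normal map $Q\to S^4$. Apply the $\pi$--$\pi$ theorem \cite[Theorem 3.3]{Wall} to $D^3\times Q\to D^3\times S^4$. It shows that $S^2\times Q\to S^2\times S^4$ is bordant to a homotopy equivalence. Pull the bundle $E\times S^4\to S^2\times S^4$ back along this bordism. Then $E\times Q$ is bordant over $Y$ to a manifold which is homotopy equivalent to $E\times S^4$ over $Y$. Hence $-16\,\Sig(E)=\Sig(E\times S^4)=0$.
\end{proof}

From now on $K(\cdot)$ denotes $K^0(\cdot)\otimes\Z_{(7)}$, and $F^j$ is its skeletal filtration. For a connected finite complex, $1+\wt K$ is a $\Z_{(7)}$-module under multiplication. Define homomorphisms $\rho,\Theta:K\to1+\wt K$ by their values on line bundles:
\begin{equation}\label{theta}
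\rho(L)=\frac{1+L}2,\qquad \Theta(L)=\frac{\rho(L)^2}{\rho(L^2)}=1-\frac{(L-1)^2}{2(L^2+1)}.
\end{equation}
Then $\rho$ commutes with the Adams operation $\psi^2$, and
\[\Theta(\xi)=\rho(2\xi-\psi^2\xi),\qquad \Theta(\ovl\xi)=\Theta(\xi).\]
The expansion $\log\frac{1+e^t}2=\frac t2+\sum_{j\geq2}(2^j-1)\frac{B_j}{j}\frac{t^j}{j!}$ computes $\rho$ on spheres. Since $B_{16}=-3617/510$, it gives
\begin{equation}\label{bern}
\rho(\xi)\equiv1-\frac{257\cdot3617}{32}\,\xi\pmod{F^{34}}\qquad\text{for }\xi\in F^{32}.
\end{equation}
The coefficient is a unit in $\Z_{(7)}$.

Suppose that $E$ and $Y$ are almost complex, with $\dim E-\dim Y=2d$. Put $T_\varpi=TE-\varpi^*TY$ and
\[\varpi_\#(\xi)=\varpi_!\big(\xi\,\rho(\ovl{T_\varpi})\big),\]
where $\varpi_!$ is the usual Gysin map, with Euler class $1-\ovl L$. The signature operator has the symbol of the Dolbeault operator twisted by $\Lambda^*T^*E$. So $\varpi_\#(1)$ is Poincar\'e dual to $\Sig(E)$, up to a unit.

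The map $\varpi_\#$ is the Gysin map for the Euler class $2(L-1)/(L+1)$. The operation $\psi^2$ multiplies this class by $2\Theta(L)$. This gives the Adams--Riemann--Roch formula
\begin{equation}\label{arr}
\varpi_\#\big(\psi^2\xi\cdot\Theta(T_\varpi)^{-1}\big)=2^d\,\psi^2\varpi_\#(\xi).
\end{equation}
Finally, $\varpi_\#$ is $K(Y)$-linear and maps $F^j$ into $F^{j-2d}$.

\section{Proofs}

\subsection{Proof of Theorem \ref{main}}\label{sec-main}
We first fix three manifolds and some classes on them.

Let $A=(\C/\Z[i])^7$ with its flat K\"ahler form, and let $\cD$ be the exterior product of seven line bundles of degree one. Let $a=dx_1\cdots dx_6\in H^6(A;\Z)$, where $x_j$ is the real part of the $j$-th coordinate. This class is pulled back from $S^6$. Let $\alpha\in K(A)$ be the corresponding pull-back of the Bott class, so that $\ch\,\alpha=a$ and $\psi^2\alpha=8\alpha$.

Let $\cH$ be the hyperplane bundle of $\C P^6$. Put $h=c_1(\cH)$ and $\eta=\cH-1$.

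Let $Y_0$ be the circle bundle of Euler number $7$ over $T^2$. Then $H_1(Y_0)=\Z^2\oplus\Z/7$. Projection to $\Z/7$ defines a flat line bundle, and we let $\beta\in\wt K(Y_0)$ be this bundle minus $1$. Under $\wt K(Y_0)\cong H^2(Y_0;\Z_{(7)})$, the class $\beta$ generates the torsion summand. We have $7\beta=0$, and $\psi^j$ is multiplication by $j$ on $\wt K(Y_0)$. Put
\[Y=Y_0\times T^{2n-31},\qquad V=Y\times T^4.\]
These are parallelisable symplectic nilmanifolds, because $Y_0\times S^1$ is a Kodaira--Thurston manifold. We omit pull-back maps from the notation.

\begin{definition}
A monotone manifold $(M^{2n},\omega)$ with a map to $A\times\C P^6\times Y$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] $\pi_2(M)\cong\Z$, with a generator on which $h=1$ and $c_1=7$.
\item[(A2)] For some integer $c$ prime to $7$, the following holds in $K(M)$ up to a constant:
\[TM+\ovl{TM}=7(\cH+\ovl\cH)-\cD^7-\ovl\cD^{\,7}+c\,\beta\alpha\eta^6.\]
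\end{itemize}
\end{definition}

Let $M$ be admissible and let $\ell\in\pi_1\Ham(M,\omega)$. By (S1) the map to the aspherical space $A\times Y$ extends to $E_\ell$, uniquely up to homotopy. The obstruction to extending $h$ lies in the torsion-free group $H^1(M;\Z)$, so it vanishes by (S1). Let $\wt h$ be an extension. It is unique up to multiples of $x$. With $\mathrm{vol}_Y$ the orientation class of $Y$, define
\[\nu(\ell)=\int_{E_\ell}\wt h^{12}\cup a\cup\mathrm{vol}_Y\ \in\Z.\]
This does not depend on $\wt h$, since $h^7=0$. It depends only on the image of $\ell$ in $\pi_1\Diff(M)$. Pulling back from a bundle over $S^2\vee S^2$ shows that $\nu$ is a homomorphism.

Theorem \ref{main} follows from three propositions.

\begin{prop}\label{propA}
If $M$ is admissible and $\gamma(\ell)<\lambda_0$, then $\nu(\ell)=0$.
\end{prop}

\begin{prop}\label{propB}
If $M$ is admissible, then $\nu(\ell)\equiv0\pmod7$ for every $\ell$.
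\end{prop}

\begin{prop}\label{propC}
There exist an admissible manifold $M$, a symplectic embedding $V\times B(1)\subset M$, an integer $k\geq1$, and elements $\wt\phi_s,g_{0,s},\dots,g_{k,s}$ of $\wt\Ham(M,\omega)$ for $0<s\leq1$, with the following properties.
\begin{enumerate}
\item The endpoints $\phi_s$ form a smooth family satisfying Theorem \ref{main}(1).
\item Each $g_{j,s}$ is generated by a Hamiltonian supported in $V\times B(s)$.
\item There is a loop $\ell_s$ with $\nu(\ell_s)=\pm120k$ and
\[\prod_{j=1}^kg_{j,s}\,\wt\phi_s\,g_{j,s}^{-1}=\ell_s\,g_{0,s}.\]
\end{enumerate}
\end{prop}

We deduce the theorem first and prove the propositions afterwards.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ell$ be any loop. By Propositions \ref{propB} and \ref{propC},
\[\nu(\ell_s\ell^k)=k\,(\pm120+\nu(\ell))\neq0.\]
Hence $\gamma(\ell_s\ell^k)\geq\lambda_0$ by Proposition \ref{propA}. Loops are central, so $\ell_s\ell^kg_{0,s}$ is a product of $k$ conjugates of $\wt\phi_s\ell$. Therefore
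\[k\,\gamma(\wt\phi_s\ell)\geq\lambda_0-\gamma(g_{0,s}).\]
The set $V\times B(s)$ can be displaced inside $V\times B(1)$ with energy $O(s^2)$. By \eqref{energy}, $\gamma(g_{0,s})\to0$. So for all small $s$ and all $\ell$ we have
\[\gamma(\wt\phi_s\ell)\geq\lambda_0/2k.\]

Fix $0<\varepsilon<\lambda_0/2k$. By Theorem \ref{kaw}, for small $s$ every $\gamma(\wt\phi_s\ell)$ lies within $\varepsilon$ of some $l\lambda_0$. The last inequality forces $l\geq1$. Thus $\gamma(\phi_s)\geq\lambda_0-\varepsilon$.
\end{proof}

\subsection{Proof of Proposition \ref{propA}}\label{sec-seidel}
Choose $\sigma$ as in Lemma \ref{scalar}, so that $\cS=c_0\in\K^\times$. Add a multiple of $x$ to $\wt h$ so that $\wt h(\sigma)=0$. We will show that $\wt h^7=0$ rationally.

The spherical classes of $E_\ell$ are $j\sigma+dC$, where $C$ generates $\pi_2(M)$. Let $*_j$ be the part of the quantum product of $E_\ell$ which counts these classes for fixed $j$, with weight $\q^d$. For degree reasons it takes values in Laurent polynomials. The product $*_0$ is associative, and (S2) gives
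\[i^*(b*_0b')=i^*b*i^*b',\qquad b*_0i_!c=i_!(i^*b*c).\]
In particular $\ker i^*$ has square zero for $*_0$, and $x*_0b=i_!i^*b$.

Put $\mathsf s(c)=x*_1i_!c$. By (S3), the invariants $\langle i_!c,i_!c'\rangle_{\sigma+dC}$ vanish for $d\neq0$ and equal $c_0\int_Mc\cup c'$ for $d=0$. So the divisor axiom gives
\[i^*\mathsf s(c)=c_0c,\qquad i^*(\wt h*_1i_!c)=0.\]
The part of degree one over $S^2$ in the identity $x*(\wt h*i_!c)=\wt h*(x*i_!c)$ is
\[x*_1(\wt h*_0i_!c)+x*_0(\wt h*_1i_!c)=\wt h*_1(x*_0i_!c)+\wt h*_0(x*_1i_!c).\]
The second term on the left and the first term on the right vanish. Thus
\begin{equation}\label{intertwine}
\mathsf s(h*c)=\wt h*_0\mathsf s(c).
\end{equation}

The variable $\q$ has degree $14$ and $h^7=0$. So the seventh quantum power of $h$ is $m\q$ for a constant $m$. Likewise the seventh $*_0$-power of $\wt h$ is $\wt h^7+m\q$, with the same $m$ by restriction to $M$. Applying \eqref{intertwine} seven times gives $\wt h^7*_0\mathsf s(1)=0$. But $\mathsf s(1)\in c_0+\ker i^*$ is invertible. Hence $\wt h^7=0$ and $\nu(\ell)=0$. \qed

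\subsection{Proof of Proposition \ref{propB}}\label{sec-congruence}
Write $E=E_\ell$, and let $\varpi:E\to Y$ be the extended map. It has relative dimension $30$. Extend $\cH$, and hence $\eta$, to $E$ by means of $\wt h$. Let $\mathfrak i$ be the kernel of $K(E)\to K(M)$. Its elements can be supported near any one fibre, so $\mathfrak i^2=0$. Note that $\eta^7\in\mathfrak i$. Put
\[\mathfrak j=7K(E)+F^{34}K(E).\]

\step{Step 1: A functional.}
Define $\mathrm{pr}:K(Y)\to\Z/7$ by restricting to $Y_0$ and projecting to the torsion summand, with $\mathrm{pr}(1)=0$ and $\mathrm{pr}(\beta)=1$. Then $\mathrm{pr}\circ\psi^2=2\,\mathrm{pr}$, $\mathrm{pr}(F^4)=0$, and $\mathrm{pr}(\beta\xi)=\operatorname{rank}\xi$. Put $\cI=\mathrm{pr}\circ\varpi_\#$. This functional vanishes on $\mathfrak j$. By Lemma \ref{sig}, and by Riemann--Roch on a fibre of $\varpi$,
\begin{equation}\label{values}
\cI(1)=0,\qquad \cI(\beta\alpha\eta^{12})=\operatorname{rank}\varpi_\#(\alpha\eta^{12})\equiv\nu(\ell).
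\end{equation}
Since $Y$ is parallelisable, $\Theta(TY)=1$. Since $2^{16}\equiv2\pmod7$, formula \eqref{arr} gives
\begin{equation}\label{arr2}
\cI\big(\psi^2\xi\cdot\Theta(TE)^{-1}\big)=2\,\cI(\xi).
\end{equation}

\step{Step 2: The class $\Theta(TE)$.}
\begin{claim}\label{thetaclaim}
There are a unit $c'\in\Z_{(7)}$ and a class $\delta'\in\mathfrak i$ such that
\[\Theta(TE)^{-1}\equiv1-c'\beta\alpha\eta^{12}-(2-\psi^2)\delta'\pmod{\mathfrak j}.\]
\end{claim}

\begin{proof}
Let $\zeta=\sum_{j=1}^6(-1)^{j-1}\eta^j/j$ be the truncated logarithm of $\cH$, and put $\xi=\frac c2\beta\alpha\zeta^6$. On $M$ we have $\zeta^6=\eta^6$. So (A2) gives
\[\Theta(TE)=\Theta(\cH)^7\,\Theta(\cD^7)^{-1}\,\Theta(\xi)\,\Theta(\delta)\qquad\text{for some }\delta\in\mathfrak i.\]
We treat the four factors in turn.

By \eqref{theta}, $\Theta(\cH)^7-1$ is congruent modulo $7$ to a multiple of $\eta^{14}$, which is zero. Similarly $\Theta(\cD^7)-1$ is congruent modulo $7$ to a multiple of $(\cD-1)^{14}$, which is zero because $\dim A=14$.

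For the third factor we use $\log(1+\eta)=\zeta+\eta^7/7+O(\eta^8)$ and $\psi^2\eta=2\eta+\eta^2$. These give the identities of polynomials over $\Z_{(7)}$
\[\psi^2\zeta=2\zeta-18\eta^7+O(\eta^8),\qquad \psi^2(\zeta^6)=64\zeta^6-3456\,\eta^{12}+O(\eta^{13}).\]
Moreover $\psi^2(\beta\alpha)=16\beta\alpha$ and $\beta\alpha\eta^{13}\in F^{34}$. Since $2-16\cdot64=-7\cdot146$ and $7\beta=0$, we obtain
\[(2-\psi^2)\xi\equiv\tfrac c2\cdot16\cdot3456\ \beta\alpha\eta^{12}\pmod{F^{34}}.\]
This class lies in $F^{32}$, and $3456=2^7\cdot3^3$. By \eqref{bern}, $\Theta(\xi)\equiv1+c'\beta\alpha\eta^{12}$ modulo $F^{34}$ with $c'$ a unit.

Finally $\rho(\delta)=1+\delta'$ with $\delta'\in\mathfrak i$, so
\[\Theta(\delta)=(1+\delta')^2(1+\psi^2\delta')^{-1}=1+(2-\psi^2)\delta'.\]
The claim follows because $\eta^{12}\in\mathfrak i$ and $\mathfrak i^2=0$.
\end{proof}

\step{Step 3: Conclusion.}
By Claim \ref{thetaclaim}, $\Theta(TE)^{-1}\equiv1$ modulo $\mathfrak i+\mathfrak j$. So \eqref{arr2} with $\xi=\delta'$ gives $\cI((2-\psi^2)\delta')=0$. Then \eqref{arr2} with $\xi=1$ gives
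\[\cI(1)-c'\,\cI(\beta\alpha\eta^{12})=2\,\cI(1).\]
By \eqref{values}, $\nu(\ell)\equiv0\pmod7$. \qed

\subsection{Proof of Proposition \ref{propC}}
The construction takes six steps.

\step{Step 1: The fibre.}
\begin{claim}\label{divisor}
There is a smooth divisor $\Sigma\subset A$ with $\mathcal O(\Sigma)=\cD^7$ which has
\begin{enumerate}
\item a Lagrangian torus $L$ with $\langle a,[L]\rangle=\pm1$;
\item a Lagrangian immersion $\iota:S^6\to\Sigma$ with $\PD[\iota]\equiv a|_\Sigma\pmod7$, having finitely many double points, none on $L$.
\end{enumerate}
\end{claim}

\begin{proof}
The bundle $\cD^7$ is very ample. Let $s_0$ be the exterior product of seven sections with simple zeros, one on each elliptic curve. For a generic section $s_1$ and small $t\neq0$, the divisor $\Sigma=\{s_0+ts_1=0\}$ is smooth. The smooth locus of $\{s_0=0\}$ contains a Lagrangian torus: take a horizontal circle avoiding the zeros in each of the first six factors, and a zero in the last. Symplectic parallel transport carries it to $\Sigma$. This gives (1).

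By the Lefschetz theorem the pair $(A,\Sigma)$ is $6$-connected. So $H_6(\Sigma)\to H_6(A)$ is onto, and by the relative Hurewicz theorem its kernel consists of spherical classes. The image of $\PD(a|_\Sigma)$ in $H_6(A)$ is dual to $a\cup7c_1(\cD)$, so it is divisible by $7$. Hence $\PD(a|_\Sigma)$ is congruent modulo $7$ to the class of a map $S^6\to\Sigma$.

This map is null-homotopic in $A$. So the pull-back of $T\Sigma$ is stably trivial, hence trivial, as is $TS^6\otimes\C$. By the Gromov--Lees theorem \cite{EM02} the map is homotopic to a Lagrangian immersion. A generic one satisfies (2).
\end{proof}

Put $F=\Sigma\times\C P^6$. Note that $\Sigma$ is connected and $\pi_2(\Sigma)=0$. Choose a function $S^6\to\R\subset\C^6\subset\C P^6$ which vanishes near $\iota^{-1}(L)$ and separates the double points of $\iota$. Together with $\iota$ it embeds an isotropic sphere $S\subset\Sigma\times\C^6\subset F$ with trivial symplectic normal bundle. We identify a neighbourhood of $S$ with a neighbourhood of $S^6\times\{0\}$ in
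\[W=T^*S^6\times\C^6,\]
with its standard form $\omega_W$. Let $O_F\subset F$ be a small neighbourhood of finitely many loops which generate $H_1(F)$ and avoid $S$ and $L\times\C P^6$. All neighbourhoods of $S$ and of $L\times\C P^6$ are taken disjoint from $O_F$.

\step{Step 2: The local model.}
Choose antipodal points $o_0,o_1\in S^6$. We use canonical coordinates $(q,p)$ on $T^*S^6$ over a neighbourhood of $o_0=\{q=0\}$, and $(u,v)$ over a neighbourhood of $o_1=\{u=0\}$. There is a compactly supported symplectomorphism $\tau$ of $T^*S^6$ such that
\begin{itemize}
\item near $(0,0)$, $\tau$ is given by $(u,v)=(-p,q)$;
\item $\tau(T^*_{o_0}S^6)$ meets $T^*_{o_1}S^6$ only at $(u,v)=(0,0)$.
\end{itemize}

To see this, start from a model Dehn twist whose angle is $\pi-|p|$ near the zero section and is less than $\pi$ off it. It satisfies the second condition, and the intersection is transverse. So near the intersection point, $\tau(T^*_{o_0}S^6)$ is a graph $v=dG(u)$ with $G(0)=0$. The flow of a cut-off of $\pm G$ preserves $T^*_{o_1}S^6$ and makes this graph $\{v=0\}$ locally. Reflect one coordinate $u_j$ if necessary. Then the germ of $\tau$ differs from the required one by a germ which preserves $T^*_{o_0}S^6$ and its orientation. Such germs form a connected group. So we can correct $\tau$ on the right by a compactly supported Hamiltonian diffeomorphism preserving $T^*_{o_0}S^6$.

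Let $\Delta\subset\R^6$ be a small ball about $q=0$. For $b\in\Diff_c(\Delta)$, with cotangent lift $b_*$, put
\[f_b=\tau\,b_*\,\tau^{-1}\,b_*^{-1}.\]
For $b$ in a compact family, the maps $f_b$ are supported in a fixed closed disc bundle $\mathcal C\subset T^*S^6$. By the two properties of $\tau$, for small $|u|$ and all $v$ they are given by
\begin{equation}\label{local}
f_b(u,v)=\big(Db(v)^{-T}u,\ b(v)\big).
\end{equation}

Let $J$ be the lens space $S^5/(\Z/7)$ with an open ball removed. Then $J\simeq P^2\cup e^3\cup e^4$. Since $\pi_{13}(P^{13})=\pi_{14}(P^{13})=0$, the identity of $P^{13}$ extends to the elevenfold suspension of $J$. Composing with the map of Lemma \ref{disc} and smoothing, we obtain
\[\bb:S^{11}\times J\to\Diff_c(\Delta),\]
equal to the identity on $\{z_0\}\times J$ and on $S^{11}\times\{y_0\}$, where $z_0,y_0$ are the base points.

Define $\ff(\xi,z,y)=(f_{\bb(z/|z|,y)}(\xi),z,y)$ on $W\times J$ for $z\neq0$, and extend it by the identity where $\xi\notin\mathcal C$. Let $\lambda_1$ be a primitive of the symplectic form of $T^*S^6$ which equals $-u\,dv$ for small $|u|$. Let $\chi$ be a function equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,\infty)$. For $R>0$ put
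\[\Lambda=\lambda_1+\chi(|z|/R)\,(\ff^*\lambda_1-\lambda_1),\qquad \Omega'=d\Lambda+\omega_{\C^6},\]
and let $Z=\mathcal C\times\{|z|\leq R\}$. Outside $Z\times J$ we have $\Omega'=\ff^*\omega_W$.

Each slice $T^*S^6\times\{(z,y)\}$ carries its standard form. After rescaling $z$, Thurston's argument shows that the restriction $\Omega'_y$ to $W\times\{y\}$ is symplectic for all $y\in J$ when $R$ is large. Fix such an $R$.

\begin{claim}\label{charts}
There are $r_1>r>0$ and symplectic embeddings
\[j_y:\big(\{|u|<r_1,\ |z|<R+2\},\omega_W\big)\to(W,\Omega'_y),\]
smooth in $y\in J$, with the following properties. The map $j_y$ is the identity where $|z|\leq R/3$, where $v\notin\Delta$, and for $y=y_0$. Its image contains $\ff_y^{-1}(\{|u|\leq r,\ |z|\leq R+1\}\setminus Z)$.
\end{claim}

\begin{proof}
By \eqref{local}, for small $|u|$ we have $\Lambda_y-\lambda_1=\langle u,\Gamma_y\rangle$, where $\Gamma_y$ is an $\R^6$-valued one-form involving only the differentials of $z$. It vanishes in the three cases listed. Along $u=0$, the segment from $\omega_W$ to $\Omega'_y$ consists of the forms
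\[(dv+t\Gamma_y)\wedge du+\omega_{\C^6},\]
up to the sign of $\Gamma_y$, and these are non-degenerate. The primitive $\langle u,\Gamma_y\rangle$ vanishes along $u=0$. So Moser's method gives $j_y$ near this set, fixing it pointwise. The neighbourhood is uniform in $v$, because $\Gamma_y=0$ for $v\notin\Delta$. Finally, by \eqref{local}, $\ff_y^{-1}$ preserves $z$ and multiplies $|u|$ by a bounded factor. This gives $r$.
\end{proof}

\step{Step 3: The loops.}
Consider $Sp(12,\R)$ acting on $\C^6$, or $U(6)$ acting on $\C P^6$, with moment map $\mu$ vanishing at the origin. A map $\vartheta$ from a manifold $Q$ to the group defines a symplectomorphism
\[\widehat\vartheta(q,p,z)=\big(q,\ p\pm\langle\mu(z),\vartheta^{-1}d\vartheta\rangle,\ \vartheta(q)z\big)\]
of $T^*Q\times\C^6$ or $T^*Q\times\C P^6$, for the appropriate sign. A path $\vartheta_t$ gives a Hamiltonian isotopy whose Hamiltonian depends only on $(q,z)$. This Hamiltonian vanishes where $z=0$ and where $\partial_t\vartheta_t=0$.

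\begin{claim}\label{loops}
There is a smooth family of Hamiltonian loops $\theta_{w,t}$ of $F$, for $w\in T^4$, whose Hamiltonians $H_{w,t}$ vanish on $O_F$, such that the following hold.
\begin{enumerate}
\item Near $S$ we have $\theta_{w,t}=\widehat\vartheta_{w,t}$. Here $\vartheta_{w,t}:S^6\to U(6)$ is supported in $\{|u|<r\}$ and is trivial for $t=0,1$.
\item Regarded as a loop of diffeomorphisms of $F\times T^4$, the family $\theta$ satisfies $\int_{E_\theta}\wt h^{12}\cup a=\pm120$.
\end{enumerate}
\end{claim}

\begin{proof}
A neighbourhood of $L$ is $T^*Q/\Z^6$, where $Q$ is a small ball of action coordinates. We take it so thin that $S$ lies in $\Sigma\times\{0\}$ over it. Choose a map $T^4\times(0,1)\times Q\to SU(6)$ with compact support which represents a generator of $\pi_{11}SU(6)$ after collapsing to $S^{11}$. The formula above gives loops $\theta^0_{w,t}$ of $F$ that fix $S$ pointwise.

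Smoothly, $E_{\theta^0}$ is the projective bundle of $\C\oplus\mathcal V$ over $S^2\times\Sigma\times T^4$. The bundle $\mathcal V$ is pulled back from a generator of $\wt K^0(S^{12})$. So its only non-zero Chern class is
\[c_6(\mathcal V)=\pm5!\,x\cup\PD[L]\cup\mathrm{vol}_{T^4}.\]
Thus $\wt h^7=-c_6(\mathcal V)\wt h$ and $\wt h^{12}=-c_6(\mathcal V)\wt h^6$. Claim \ref{divisor}(1) now gives (2) for $\theta^0$.

It remains to deform $\theta^0$ near $S$. Let $G$ be a symplectic germ fixing $S$ pointwise, and conjugate it by the scaling $(q,p,z)\mapsto(q,\delta^2p,\delta z)$. Since $DG$ preserves the symplectic orthogonal of $TS$, the $p$-component of $G$ has no term linear in $z$. So the conjugates extend smoothly to $\delta=0$. The limit is $\widehat G_1$, where $G_1:S^6\to Sp(12,\R)$ is the derivative of $G$ on the symplectic normal bundle.

Apply this to $G=\theta^0_{w,t}$. Then retract $Sp(12,\R)$ to $U(6)$. The resulting maps are all trivial at some point of $S^6$. Precompose them with a self-map of $S^6$, homotopic to the identity, which sends the complement of a small disc about $o_1$ to that point. In this way we obtain a homotopy of germs, fixing $S$ pointwise and trivial for $t=0,1$, from $\theta^0$ to a family as in (1).

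This homotopy is generated by unique Hamiltonian germs vanishing on $S$. Cutting them off extends it to a homotopy of families of loops on $F$, which changes $\theta^0$ only near $S$. Its end is the required $\theta$.
\end{proof}

Let $H^0_{w,t}$ be the Hamiltonian of $\widehat\vartheta_{w,t}$ on $W$. Let $\chi'$ be a function on $W$ with compact support in $\{|z|<R+1\}$ which equals $1$ near $Z$. The flow $\widehat\vartheta_{w,t}$ preserves $u$ and $|z|$, and it shifts $v$ by an amount bounded in terms of $|z|$. So for some $R'$, larger than the radius of $\Delta$, all its trajectories meeting the support of some $\chi'H^0_{w,t}$ lie in
\[\mathcal K=\{|u|\leq r,\ |v|\leq R',\ |z|\leq R+1\}.\]
Let $U$ be the convex Darboux domain $\{|u|<r_1,\ |v|<R'+1,\ |z|<R+2\}$. By Claim \ref{charts},
\begin{equation}\label{inside}
\ff_y^{-1}(\mathcal K\setminus Z)\subset j_y(U)\qquad\text{for all }y\in J.
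\end{equation}

Let $W'\subset W$ be the product of an open disc bundle and a ball, large enough to contain $Z$, the support of $\chi'$, and the closures of all $j_y(U)$. The maps $\widehat\vartheta_{w,t}$ commute with the scaling $(q,p,z)\mapsto(q,\delta^2p,\delta z)$. We may therefore multiply the symplectic form of $F$ by a large constant and assume that $W'\subset\Sigma\times\C^6$ is symplectically embedded, with $\theta_{w,t}=\widehat\vartheta_{w,t}$ on $W'$.

\step{Step 4: The manifold.}
Glue the \emph{inner chart} $W'\times J$ to the \emph{outer chart} $(F\setminus Z)\times J$ by the map $\ff$ on $(W'\setminus Z)\times J$. The result is a bundle over $J$ whose fibre over $y_0$ is $F$. The form $\Omega'$ and the form of $F$ fit together to a closed, fibrewise symplectic form $\Omega$.

Choose a smooth based map $Y_0\to J$ inducing the projection $H_1(Y_0)\to\Z/7$. We also write $y_0$ for the base points of $Y_0$ and $Y$. Let $M\to V$ be the pull-back of our bundle under $V\to Y_0\to J$. Then $\dim M=24+(2n-24)=2n$. We are in the setting of Section \ref{sec-fibred}, with $O=O_F\times V$. We give $M$ the form $\omega_\kappa$, with $\kappa$ to be chosen in Step 6.

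The inclusion $W'\to A\times\C^6$ is null-homotopic. Deform the inclusion $F\to A\times\C P^6$ near $W'$, inside $A\times\C^6$, so that it becomes constant on $W'$. It then extends over $M$. Together with the projection to $Y$ this gives the map $M\to A\times\C P^6\times Y$.

\begin{claim}
For large $\kappa$, $(M,\omega_\kappa)$ is admissible.
\end{claim}

\begin{proof}
Since $V$ is aspherical, $\pi_2(M)=\pi_2(F)$ is generated by a line in $\C P^6$. So $M$ is monotone and (A1) holds.

On $F$ we have $TF\oplus\cD^7\oplus\C\cong\C^7\oplus\cH^{\oplus7}$, and $\cD$ and $\cH$ are trivialised over $W'$. This isomorphism persists on the outer chart. Also $TV$ is trivial as a real bundle. So, up to a constant, the class
\[TM+\ovl{TM}-7(\cH+\ovl\cH)+\cD^7+\ovl\cD^{\,7}\]
is the image of a compactly supported class $\xi$ on the inner chart $W'\times V$. The class $\xi$ is pulled back from $W'\times Y_0$ and vanishes over $y_0$. The compactly supported $K$-theory of $W'$ is free on the Gysin classes $[S]$ and $[pt]$ of the sphere $S^6\times\{0\}$ and of a point. Hence
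\[\xi=[S]\,\xi_1+[pt]\,\xi_2,\qquad \xi_1,\xi_2\in\wt K(Y_0).\]

To find $\xi_1$, restrict to $\{u=0\}\cong\R^6\times\C^6$. There $[S]$ becomes a generator and $[pt]$ becomes zero. The restriction of $\xi$ is clutched, on the sphere $S^{17}$ at infinity, by the complexified derivative of $\ff$. By \eqref{local} this derivative is block triangular, with diagonal blocks $D\bb^{-T}$, $D\bb$ and the identity. So $\xi_1$ is, up to sign, twice the class of $D\bb$.

By Lemma \ref{disc}, the class of $D\bb$ in $\wt K(J)$ restricts to a generator of $\wt K(P^2)$. Hence it pulls back to a non-zero multiple of $\beta$ on $Y_0$. Thus $\xi_1=c\beta$ with $c$ prime to $7$.

Next we compute the image of $[S]$ in $K(M)$. Slide $S^6\times\{0\}\times V$ along the ray through $z_0$, on which $\ff$ is the identity, into the outer chart. By general position we can then homotope it in the outer chart to $\iota\times\id_V$, inside $\Sigma\times\{z_\infty\}\times V$, where $z_\infty\in\C P^6\setminus\C^6$. The Gysin class of this last submanifold is $\eta^6$.

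Since $\dim\Sigma=12$, the Chern character identifies $K(\Sigma)$ with $H^{ev}(\Sigma;\Z_{(7)})$. The class $\ch(\iota_!1)$ is $\PD[\iota]$ plus a top-dimensional class. By Claim \ref{divisor}(2), $\iota_!1$ is congruent modulo $7$ to $\alpha$ plus a multiple of the point class. Since $7\beta=0$, the image of $\xi$ in $K(M)$ is therefore
\[c\,\beta\alpha\eta^6+[pt]\,\xi_3\qquad\text{with }\xi_3\in\wt K(Y_0).\]
This image is invariant under conjugation, and so is its first term. Conjugation changes the sign of the second term, which must therefore vanish. This proves (A2).
\end{proof}

\step{Step 5: Cutting off the loops.}
The function $H_{w,t}-\chi'H^0_{w,t}$ on $F$ is constant near $Z$. Hence it extends from the outer chart to $M$, with $w$ the $T^4$-coordinate of $V$. It generates a fibred Hamiltonian isotopy $\Phi_t$.

A trajectory of $\theta$ which avoids the support of $\chi'H^0$ is a closed trajectory of $\Phi_t$. So $\Phi_1$ is the identity near $Z$, and in the outer chart it is supported in $\mathcal K\setminus Z$. By \eqref{inside} we obtain a smooth map
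\[\Psi^0:J\times T^4\to\Symp_c(U),\qquad \Psi^0_{y,w}=j_y^{-1}\,\Phi_{1}\,j_y.\]

Over $y_0$ the fibre is $F$ itself. There we may use the Hamiltonians $H_{w,t}-\delta\chi'H^0_{w,t}$ for $0\leq\delta\leq1$. Their time-one maps are supported in $\mathcal K\subset U$, and for $\delta=0$ we recover the loop $\theta$. This has two consequences.
\begin{itemize}
\item[(a)] Over $y_0$, the path $\Phi_t$ is homotopic, with fixed endpoints, to $\theta$ followed by a path supported in $U\times T^4$.
\item[(b)] $\Psi^0$ is null-homotopic on $\{y_0\}\times T^4$.
\end{itemize}

By (b), the class of $\Psi^0$ comes from the group of homotopy classes of maps
\[\big(J\times T^4,\{y_0\}\times T^4\big)\to\big(\Symp_c(U),\id\big).\]
This group has a finite filtration by subquotients of the groups
\[H^j\big(J\times T^4,\{y_0\}\times T^4;\pi_j\Symp_c(U)\big);\]
see \cite[Chapter X]{Wh78}. Each of these is killed by $7$. Hence $(\Psi^0)^k$ is null-homotopic for some $k\geq1$.

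\step{Step 6: Shrinking the endpoint.}
On a small ball about the origin of $U$, every $j_y$ is the identity and $\Omega=\omega_W$. After multiplying $\Omega$ by a constant we may call this ball $B(1)$. This gives the embedding $V\times B(1)\subset M$.

Choose a ball $B(r')$ and compactly supported Hamiltonian diffeomorphisms $g_1,\dots,g_k$ of $B(1)$ which translate $B(r')$ to $k$ disjoint balls. Choose $s_0$ with $s_0U\subset B(r')$. Continue $\Phi_t$ by the Alexander isotopy $j_y\Psi^0_sj_y^{-1}$, with $s$ decreasing from $1$ to $s_0$. This is a fibred Hamiltonian isotopy, because $H^1_c(U)=0$. We still call the whole path $\Phi_t$. Its endpoint is a map $\Psi:V\to\Symp_c(B(r'))$.

The map $\Psi'=\prod_jg_j\Psi g_j^{-1}$ is homotopic to $\Psi^k$. So there is a smooth path $G_t$ from $\id$ to $\Psi'$ in the space of maps $V\to\Symp_c(B(1))$. Now fix $\kappa$ large enough for the paths $\Phi_t$ and $G_t$ and for Lemma \ref{rescale}, and put $\omega=\omega_\kappa$. We define:
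\begin{itemize}
\item $\wt\phi_s$ as the path $\Phi_t^\kappa$ followed by $\Psi_{s'}^\kappa$, with $s'$ decreasing from $1$ to $s$;
\item $g_{0,s}$ as the path $t\mapsto(G_t)_s^\kappa$;
\item $g_{j,s}$, for $j\geq1$, as the rescaling of an isotopy from $\id$ to $g_j$, times $\id_V$.
\end{itemize}
Properties (1) and (2) follow from Lemma \ref{rescale}. Here we use that the complement of $V\times B(s)$ is connected, so that the Hamiltonians can be normalised to vanish on it. The same lemma shows that $\prod_{j\geq1}g_{j,s}\wt\phi_sg_{j,s}^{-1}$ and $g_{0,s}$ have the same endpoint. They therefore differ by a loop $\ell_s$.

It remains to compute $\nu(\ell_s)$. Undoing the Moser corrections deforms $\ell_s$, in $\Diff(M)$, to a loop $\ell'$ which preserves the fibres over $V$. Then $E_{\ell'}\to Y$ is a fibre bundle, and $\nu(\ell_s)$ is the integral of $\wt h^{12}\cup a$ over its fibre at $y_0$.

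By (a), the restriction of $\ell'$ to $F\times T^4$ is homotopic to the product of $\theta^k$ and a loop supported in $U\times T^4$. The map to $\C P^6$ is constant on $U$, so it extends over the fibration of the second loop. That loop therefore contributes zero. Claim \ref{loops}(2) gives $\nu(\ell_s)=\pm120k$. \qed

\section{Proofs of applications}

\subsection{The support of a Hamiltonian diffeomorphism}
\begin{proof}[Proof of Corollary \ref{support}]
The support of $\phi_s$ lies in $V\times B(s)$, which has displacement energy $O(s^2)$. The Hofer norm dominates $\gamma$, so both lower bounds follow from Theorem \ref{main}(2).
\end{proof}

\subsection{Hamiltonian homeomorphisms}
\begin{proof}[Proof of Corollary \ref{homeo}]
For $s'\leq s$, the path from $\phi_s$ to $\phi_{s'}$ is generated by a Hamiltonian supported in $V\times B(s)$. By \eqref{energy}, $\gamma(\phi_s^{-1}\phi_{s'})=O(s^2)$. So the family is Cauchy, and its limit is non-trivial by Theorem \ref{main}(2). By Proposition \ref{propC} and the bi-invariance of $\gamma$,
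\[\gamma(\phi_s^k)\leq\gamma(g_{0,s})+2\sum_{j=1}^k\gamma(g_{j,s})=O(s^2).\]
Hence the limit has order dividing $k$. This proves (1).

Seyfaddini \cite{Sey13} proved, on every closed symplectic manifold, that $\gamma(\phi_H^1)$ tends to zero with $\max_td_{C^0}(\id,\phi_H^t)$. Choose $\delta$ so that this maximum being at most $\delta$ implies $\gamma(\phi^1_H)<\lambda_0/2$. Then (2) follows from Theorem \ref{main}(2).
\end{proof}

\end{document}
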